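\RequirePackage{fix-cm}
\documentclass[smallextended]{svjour3}
\smartqed
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{enumerate}

\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Incompressible needles under non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We prove that on a compact weighted manifold of non-negative Ricci curvature two independent random points can be joined by a random curve which is distributed according to the reference measure at every instant, and whose mean energy is at most $900$ times the mean squared distance. The same holds for the end-points of a stationary Brownian motion run for any time. Geodesics, on which the segment inequality of Cheeger and Colding is based, lose a factor exponential in the dimension. We deduce a Payne--Weinberger inequality for maps into arbitrary metric spaces, estimates for transport of vector measures, and a decomposition into curves that approximately balances all linear constraints at once. No constant depends on the dimension or on the number of constraints. Exact mass balance on totally geodesic leaves, already for two constraints, forces constant curvature.
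\end{abstract}

\section{Introduction}

This paper asks what remains of the localisation technique on a Riemannian manifold when one linear constraint is replaced by arbitrarily many. We begin by recalling the technique and the origin of the question.

\subsection{Localisation}\label{ssec:loc}

Let $\mu$ be a log-concave probability measure on $\mathbb{R}^n$ and let $f$ be a real function with $\int fd\mu=0$. Repeated bisection by hyperplanes represents $\mu$ as a mixture of log-concave measures on line segments, the \emph{needles}, on each of which $f$ still has mean zero. This last property is the \emph{mass balance condition}. The method goes back to Payne and Weinberger \cite{PW}, and was developed by Gromov and V.~Milman \cite{GM}, Lov\'asz and Simonovits \cite{LS}, and Kannan, Lov\'asz and Simonovits \cite{KLS}. Its first application was a Poincar\'e inequality on convex domains with a constant independent of the dimension. If $f$ takes values in $\mathbb{R}^m$, bisection produces convex pieces of dimension at most $m$; see \cite{Gromov}, \cite{FG}.

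Klartag \cite{Klartag} carried the case $m=1$ over to weighted Riemannian manifolds with Ricci curvature bounded below. His needles are the transport rays of an optimal potential for the measure $fd\mu$. In \cite[Chapter 6]{Klartag} he asked for a version with several constraints, and conjectured that in Euclidean space it is furnished by the leaves of a $1$-Lipschitz map $u\colon\mathbb{R}^n\to\mathbb{R}^m$ that maximises $\int\langle u,f\rangle d\mu$. Ciosmak \cite{Ciosmak1} developed the corresponding theory of optimal transport of vector measures, and showed that for $m>1$ these leaves need not satisfy the mass balance condition.

On manifolds the difficulty does not lie in the choice of the variational problem. We observe in Proposition \ref{pro:rigid} that balanced, totally geodesic leaves are available only in constant curvature. One is thus led to ask whether the \emph{conclusions} of localisation survive. The most basic of them is the following.

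Let $(M,d,\mu)$ be a compact weighted manifold of non-negative Ricci curvature, with $\mu(M)=1$, and put
\begin{equation*}
\sigma^2=\int_{M\times M}d(x,y)^2d\mu(x)d\mu(y).
\end{equation*}
Needle decomposition shows that for real Lipschitz functions $u$
\begin{equation}\label{eqn:pw}
\int_{M\times M}\abs{u(x)-u(y)}^2d\mu(x)d\mu(y)\leq C\sigma^2\int_M\abs{\nabla u}^2d\mu,
\end{equation}
with a universal constant $C$; see \cite{PW}, \cite{KLS}, \cite{Milman}, \cite{Klartag}. Does (\ref{eqn:pw}) hold for vector-valued maps, if $\abs{\nabla u}$ stands for the local Lipschitz constant, that is, for the operator norm of the derivative? This is the norm that enters the duality for vector measures in \cite{Ciosmak1}.

The known arguments depend on a dimension. Summation over coordinates yields the Hilbert--Schmidt norm, and is not available for general normed targets. The proof of Rajala \cite{Rajala} is dimension-free, but it splits the space at a median of $u$. The equivalence of scalar and Banach-valued Poincar\'e inequalities, due to Heinonen, Koskela, Shanmugalingam and Tyson \cite{HKST}, involves the doubling constant. The segment inequality of Cheeger and Colding \cite[Theorem 2.11]{CC} applies to any target. In the form given to it by Lott and Villani \cite{LV}, it says that on an unweighted manifold of dimension $n$ the law at any time of the geodesic joining two independent points is at most $2^n\mu$. For geodesics an exponential loss is unavoidable. Indeed, the midpoint of two independent uniform points of the Euclidean unit ball has second moment at most $1/2$. It therefore lies, with probability at least $1/9$, in the concentric ball of radius $3/4$, whose measure is $(3/4)^n$.

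\subsection{Incompressible needles}

We answer the question in the affirmative by allowing the needles to bend. Theorem \ref{thm:main}, our main result, provides a random curve $\gamma\colon[0,1]\to M$ such that
\begin{enumerate}[i)]
\item $\gamma(s)$ has law $\mu$ for every $s\in[0,1]$,
\item $\gamma(0)$ and $\gamma(1)$ are independent,
\item $\displaystyle\E\int_0^1\abs{\dot\gamma(s)}^2ds\leq 900\,\E\, d\big(\gamma(0),\gamma(1)\big)^2$.
\end{enumerate}
By the first property $\mu$ is a mixture of measures on curves. The second takes the place of mass balance: it says that $\E[f(\gamma(0))\mid\gamma(1)]=0$ for \emph{every} $f$ of mean zero. By the third, the curves have the least possible energy up to a universal factor. The theorem holds on all scales, in that the independent pair may be replaced by the end-points of a stationary Brownian motion run for any time.

Theorem \ref{thm:poincare} then gives (\ref{eqn:pw}), and its $L^p$ versions for $p\geq2$, for maps into any metric space. The identity map of $M$ shows that the constant $C\sigma^2$ is of the right order on every manifold. Corollary \ref{cor:flux} is the dual estimate for transport of vector measures. Corollary \ref{cor:balance} gives a decomposition of $\mu$ into curves of length of order $\sigma/\epsilon^2$ on which all constraints are balanced up to an error $\epsilon$.

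Laws of curves with the first property are the generalised incompressible flows of Brenier \cite{Brenier}. He constructed flows of finite action on the cube, and Ambrosio and Figalli \cite{AF} did so on its measure-preserving Lipschitz images. Corollary \ref{cor:brenier} determines, up to a universal factor, the least action that suffices for all boundary data on $M$. For the Gaussian measure our curve may be replaced by the rotation $X\cos\theta+Y\sin\theta$ of Maurey and Pisier \cite{Pisier}, and the theorem may be seen as a substitute for this rotation under a Ricci curvature bound. We know of no earlier dimension-free result of this kind on manifolds.

Let us explain the idea of the proof. Let $I(t)$ be the mean Fisher information of the heat kernel at time $t$. Following the flow lines of the heat equation, as in \cite{OV} and \cite{KM}, one may pass from a point to an independent point at the cost $\int_0^\infty\sqrt{I(t)}dt$. This is an $\ell^1$ sum of the costs $t\sqrt{I(t)}$ of the dyadic scales, whereas $\sigma$ controls only their $\ell^2$ sum. We therefore treat all the scales simultaneously. We represent a point as the end of a chain of Brownian steps, two for each scale. The duration of each step oscillates, and the step is replaced by an independent one at the moment when its duration vanishes. Random phases make the velocities due to different scales orthogonal. A very short step moves very fast, but the next scale of the chain damps this motion; this is the content of Lemma \ref{lem:energy}. The two ways of transporting a heat kernel that we use are known. One comes from the heat semigroup on $1$-forms \cite{HSU}, \cite{DL}, and the other was used by Gigli and Mantegazza \cite{GiMa}.

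We do not claim that the constant $900$ is optimal. Our estimate is an $L^2$ estimate, and we have not been able to decide whether Theorem \ref{thm:poincare} holds for $1\leq p<2$. In particular, it does not contain the segment inequality, which is an $L^1$ statement.

\subsection{Outline of the paper}

In Section \ref{sec:heat} we collect the required facts on the heat kernel. Section \ref{sec:needles} contains the construction of the needles and the proof of Theorem \ref{thm:main}. In Section \ref{sec:vector} we derive the Poincar\'e inequality and the estimates for vector measures, and we return to the mass balance condition.

\section{Transport of heat kernels}\label{sec:heat}

Throughout, $M$ is a compact, connected, smooth Riemannian manifold of dimension $n$, with distance $d$. Its boundary is either empty, or smooth with non-negative second fundamental form $\mathrm{II}$. It carries a probability measure $d\mu=e^{-V}d\mathrm{vol}$, where $V$ is smooth and
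\begin{equation*}
\Ric+\nabla^2V\geq0.
\end{equation*}
The letter $C$ denotes universal constants, and $C_M$ denotes constants that may depend on $(M,d,\mu)$.

We write $\dv$ for the divergence with respect to $\mu$ and put $L=\dv\nabla$. Let $P_t=e^{tL}$, with the Neumann boundary condition, and let $p_t(x,y)$ be its kernel with respect to $\mu$. The kernel is smooth, positive and symmetric. It satisfies $p_t\leq C_M\max(1,t^{-n/2})$, and it tends uniformly to $p_\infty=1$ as $t\to\infty$. For $T\in(0,\infty]$ we set
\begin{equation*}
d\eta_T(x,y)=p_T(x,y)d\mu(x)d\mu(y),\qquad \sigma_T^2=\int_{M\times M}d(x,y)^2d\eta_T(x,y).
\end{equation*}
Thus $\eta_\infty=\mu\otimes\mu$ and $\sigma_\infty=\sigma$, while $\sigma_T\to0$ as $T\to0$.

We shall use two standard consequences of the curvature assumption. The first is the pair of local Poincar\'e inequalities
\begin{equation}\label{eqn:local}
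2t\abs{\nabla P_t\varphi}^2\leq P_t(\varphi^2)-(P_t\varphi)^2\leq 2tP_t(\abs{\nabla\varphi}^2),
\end{equation}
valid for smooth $\varphi$; see \cite[Section 4.7]{BGL} and, for manifolds with boundary, \cite[Chapter 3]{Wang}. The second is the evolution variational inequality; see \cite{AGS1}, \cite{AGS2}. Let $W_2$ be the quadratic Wasserstein distance and $\Ent$ the entropy relative to $\mu$. For all probability measures $\nu,\nu'$ with $\Ent(\nu')<\infty$, and all finite $T$,
\begin{equation}\label{eqn:evi}
\int_0^T\big(\Ent(P_t\nu)-\Ent(\nu')\big)dt\leq\frac12W_2^2(\nu,\nu')-\frac12W_2^2(P_T\nu,\nu').
\end{equation}

\begin{definition}
For $t>0$ and $\xi\in T_xM$ we define the \emph{Fisher information} by
\begin{equation*}
J_t(x,\xi)=\int_M\frac{\langle\nabla_xp_t(x,y),\xi\rangle^2}{p_t(x,y)}d\mu(y),\qquad
I(t)=\int_{M\times M}\frac{\abs{\nabla_xp_t(x,y)}^2}{p_t(x,y)}d\mu(x)d\mu(y).
\end{equation*}
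\end{definition}

By symmetry, $\nabla_x$ may be replaced by $\nabla_y$ in the formula for $I(t)$. The function $h=\langle\nabla_x\log p_t(x,\cdot),\xi\rangle$ satisfies $P_th(x)=0$ and
\begin{equation*}
J_t(x,\xi)=P_t(h^2)(x)=\langle\nabla P_th(x),\xi\rangle.
\end{equation*}
Hence the first inequality in (\ref{eqn:local}) gives
\begin{equation}\label{eqn:fisher}
J_t(x,\xi)\leq\frac{\abs{\xi}^2}{2t}.
\end{equation}

Suppose that the point $x$ moves with velocity $\xi$. The next lemma offers two velocity fields that carry the measure $P_t\delta_x$ along with it. The first is bounded pointwise. The second is small whenever the heat kernel is insensitive to the direction $\xi$.

\begin{lemma}\label{lem:lifts}
There exist linear maps $K_t(x,y),G_t(x,y)\colon T_xM\to T_yM$, depending smoothly on $t>0$ and on $x,y\in M$, with the following properties.
\begin{enumerate}[i)]
\item For $A\in\{K,G\}$ and $\xi\in T_xM$, the vector field $y\mapsto A_t(x,y)\xi$ is tangent to $\partial M$ and
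\begin{equation}\label{eqn:lift}
\dv_y\big(p_t(x,y)A_t(x,y)\xi\big)=-\langle\nabla_xp_t(x,y),\xi\rangle.
\end{equation}
\item The operator norm of $K_t(x,y)$ is at most one.
\item For $\xi\in T_xM$,
\begin{equation}\label{eqn:G}
\int_M\abs{G_t(x,y)\xi}^2p_t(x,y)d\mu(y)\leq2tJ_t(x,\xi)\leq\abs{\xi}^2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We identify vectors with covectors. Let $R_t$ be the heat semigroup of the weighted Hodge Laplacian on $1$-forms, with absolute boundary conditions. It is self-adjoint in $L^2(\mu)$, it has a smooth kernel $q_t(x,y)\colon T_yM\to T_xM$, and $dP_t\varphi=R_td\varphi$.

Let $\omega$ be a smooth $1$-form supported in the interior of $M$, and let $\omega_t=R_t\omega$. The Bochner formula gives
\begin{equation*}
(L-\partial_t)\abs{\omega_t}^2=2\abs{\nabla\omega_t}^2+2(\Ric+\nabla^2V)(\omega_t,\omega_t)\geq2\abs{\nabla\omega_t}^2.
\end{equation*}
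By the boundary conditions, the outer normal derivative of $\abs{\omega_t}^2$ equals $-2\mathrm{II}(\omega_t,\omega_t)\leq0$. Thus $(\abs{\omega_t}^2+\epsilon)^{1/2}$ is a subsolution of the Neumann heat equation for every $\epsilon>0$. The maximum principle yields
\begin{equation}\label{eqn:dom}
\abs{R_t\omega}\leq P_t\abs{\omega}.
\end{equation}
Letting $\omega$ concentrate at a point, we find that $\norm{q_t(x,y)}\leq p_t(x,y)$. Put
\begin{equation*}
K_t(x,y)=\frac{q_t(y,x)}{p_t(x,y)}.
\end{equation*}
Its norm is at most one. The field $y\mapsto q_t(y,x)\xi$ obeys the boundary conditions, so it is tangent to $\partial M$. For every smooth $\varphi$,
\begin{equation*}
\int_M\varphi(y)\langle\nabla_xp_t(x,y),\xi\rangle d\mu(y)=\langle R_td\varphi(x),\xi\rangle=\int_M\langle\nabla\varphi(y),q_t(y,x)\xi\rangle d\mu(y).
\end{equation*}
Integration by parts gives (\ref{eqn:lift}) for $K$.

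The right-hand side of (\ref{eqn:lift}) has $\mu$-mean zero in $y$. Hence the Neumann problem
\begin{equation*}
\dv\big(p_t(x,\cdot)\nabla\psi\big)=-\langle\nabla_xp_t(x,\cdot),\xi\rangle
\end{equation*}
has a unique solution $\psi$ of mean zero. It is linear in $\xi$ and, by elliptic regularity, smooth in all variables. Put $G_t(x,y)\xi=\nabla\psi(y)$. By the Cauchy--Schwarz inequality and the second inequality in (\ref{eqn:local}),
\begin{equation*}
\begin{aligned}
P_t(\abs{\nabla\psi}^2)(x)&=\int_M\big(\psi(y)-P_t\psi(x)\big)\langle\nabla_xp_t(x,y),\xi\rangle d\mu(y)\\
&\leq\big(2tP_t(\abs{\nabla\psi}^2)(x)\big)^{1/2}J_t(x,\xi)^{1/2}.
\end{aligned}
\end{equation*}
Together with (\ref{eqn:fisher}), this proves (\ref{eqn:G}).\qed
\end{proof}

\begin{lemma}\label{lem:info}
The function $I$ is non-increasing, and for all $t,T\in(0,\infty)$
\begin{equation}\label{eqn:budget}
\int_0^TsI(s)ds\leq\frac12\sigma_T^2,
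\end{equation}
\begin{equation}\label{eqn:crude}
tI(t)\leq C_M\big(1+\log_+(1/t)\big).
\end{equation}
\end{lemma}
\begin{proof}
The bound on $q_s$ gives $\abs{\nabla P_s\varphi}\leq P_s\abs{\nabla\varphi}$. For positive $\varphi$ it follows that
\begin{equation*}
\frac{\abs{\nabla P_s\varphi}^2}{P_s\varphi}\leq P_s\Big(\frac{\abs{\nabla\varphi}^2}{\varphi}\Big).
\end{equation*}
Taking $\varphi=p_t(x,\cdot)$ and integrating, we get $I(t+s)\leq I(t)$.

Let $H(t)=\int_M\Ent(P_t\delta_x)d\mu(x)$. Then $H\geq0$ and $H'=-I$. Apply (\ref{eqn:evi}) with $\nu=\delta_x$ and $\nu'=P_T\delta_x$, and integrate in $x$. We obtain
\begin{equation*}
\int_0^TsI(s)ds=\int_0^T\big(H(t)-H(T)\big)dt\leq\frac12\int_MW_2^2(\delta_x,P_T\delta_x)d\mu(x)=\frac12\sigma_T^2.
\end{equation*}
Finally, $\frac t2I(t)\leq H(t/2)-H(t)\leq\log\max p_{t/2}$, which gives (\ref{eqn:crude}).\qed
\end{proof}

\section{Incompressible needles}\label{sec:needles}

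\begin{definition}
An \emph{incompressible flow} is a Borel probability measure $Q$ on $C([0,1],M)$ under which $\gamma(s)$ has law $\mu$ for every $s\in[0,1]$. It \emph{realises} a measure $\eta$ on $M\times M$ if $(\gamma(0),\gamma(1))$ has law $\eta$. Its \emph{action} is
\begin{equation*}
\mathcal{A}(Q)=\int\int_0^1\abs{\dot\gamma(s)}^2ds\,dQ(\gamma),
\end{equation*}
where the inner integral is infinite if $\gamma$ is not absolutely continuous.
\end{definition}

A flow that realises $\eta_T$ has action at least $\sigma_T^2$. Our aim is to reverse this inequality.

Fix $T\in(0,\infty)$ and an integer $k\geq2$, and put $N=2k$. Let $t_1,\dotsc,t_k$ be determined by
\begin{equation*}
t_{j+1}=\frac{t_j}2,\qquad \sum_{j=1}^kt_j=\frac T2.
\end{equation*}
To a vector of angles $\theta\in\Theta=(\mathbb{R}/\pi\mathbb{Z})^k$ we attach the \emph{durations}
\begin{equation*}
\tau_{2j-1}=t_j\cos^2\theta_j,\qquad\tau_{2j}=t_j\sin^2\theta_j,\qquad j=1,\dotsc,k.
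\end{equation*}
We say that the indices $2j-1$ and $2j$ belong to the \emph{scale} $j$. The angles will turn with speed $\pi$, so we set
\begin{equation*}
\dot\tau_{2j-1}=-\pi t_j\sin2\theta_j,\qquad\dot\tau_{2j}=\pi t_j\sin2\theta_j.
\end{equation*}
Call $\theta$ \emph{regular} if no duration vanishes. In that case
\begin{equation}\label{eqn:rates}
\frac{\dot\tau_{2j-1}^2}{\tau_{2j-1}}=4\pi^2t_j\sin^2\theta_j,\qquad\frac{\dot\tau_{2j}^2}{\tau_{2j}}=4\pi^2t_j\cos^2\theta_j.
\end{equation}

For regular $\theta$ let $\nu_\theta$ be the probability measure on $M^{N+1}$ given by
\begin{equation*}
d\nu_\theta(x_0,\dotsc,x_N)=\prod_{i=1}^Np_{\tau_i}(x_{i-1},x_i)\,d\mu(x_0)\dotsm d\mu(x_N),
\end{equation*}
and let $\E_\theta$ denote the integral with respect to it. Under $\nu_\theta$ the points form a Markov chain, each $x_i$ has law $\mu$, and the law of $x_N$ given $x_0$ is $P_{T/2}\delta_{x_0}$.

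We now define the velocity $v^i_r\in T_{x_r}M$, for $1\leq i\leq r\leq N$, with which the point $x_r$ responds to the change of $\tau_i$. If $i$ belongs to a scale $j<k$, let $r(i)\in\{2j+1,2j+2\}$ be the index with the larger duration, and the smaller index in case of a tie. Then
\begin{equation}\label{eqn:long}
\frac{t_j}4\leq\tau_{r(i)}\leq\frac{t_j}2.
\end{equation}
If $i$ belongs to the scale $k$, put $r(i)=\infty$. Set
\begin{equation*}
v^i_i=-\dot\tau_i\nabla_{x_i}\log p_{\tau_i}(x_{i-1},x_i)
\end{equation*}
and, for $r>i$,
\begin{equation*}
v^i_r=\begin{cases}G_{\tau_r}(x_{r-1},x_r)v^i_{r-1}&\text{if }r=r(i),\\ K_{\tau_r}(x_{r-1},x_r)v^i_{r-1}&\text{otherwise.}\end{cases}
\end{equation*}
The total velocities are $w_0=0$ and
\begin{equation*}
w_r=\sum_{i=1}^rv^i_r.
\end{equation*}
The vector $w_r$ depends only on $\theta$ and $x_0,\dotsc,x_r$, and it is tangent to $\partial M$ when $x_r\in\partial M$. By the heat equation and (\ref{eqn:lift}), the function $p=p_{\tau_r}(x_{r-1},x_r)$ satisfies
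\begin{equation}\label{eqn:cont}
\dot\tau_r\,\partial_tp+\langle\nabla_{x_{r-1}}p,w_{r-1}\rangle+\dv_{x_r}(pw_r)=0.
\end{equation}
Lastly, let
\begin{equation*}
U_j=v^{2j-1}_N+v^{2j}_N
\end{equation*}
be the contribution of the scale $j$ to $w_N$.

\begin{lemma}\label{lem:energy}
Let $\theta$ be regular.
\begin{enumerate}[i)]
\item If $i$ belongs to the scale $j$ and $r\geq i$, then
\begin{equation}\label{eqn:undamped}
\E_\theta\abs{v^i_r}^2\leq4\pi^2t_j\tau_iI(\tau_i).
\end{equation}
\item If $j<k$, then
\begin{equation}\label{eqn:damped}
\E_\theta\abs{U_j}^2\leq4\pi^2t_j^2I(t_j/4).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\E_\theta\abs{v^i_i}^2=\dot\tau_i^2I(\tau_i)$. The vector $v^i_{r-1}$ is a function of $x_0,\dotsc,x_{r-1}$, and given these points $x_r$ has law $P_{\tau_r}\delta_{x_{r-1}}$. By Lemma \ref{lem:lifts}, therefore, $\E_\theta\abs{v^i_r}^2$ is non-increasing in $r$. With (\ref{eqn:rates}) this proves (\ref{eqn:undamped}).

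Suppose now that $i$ belongs to a scale $j<k$, and put $\Lambda=\dot\tau_i^2/(2\tau_i)$. We claim that for $i\leq l<r(i)$ and every bounded Borel vector field $\xi$ on $M$,
\begin{equation}\label{eqn:spread}
\E_\theta\langle v^i_l,\xi(x_l)\rangle^2\leq\Lambda\int_M\abs{\xi}^2d\mu.
\end{equation}
In other words, the velocity may be large, but it is not large in any prescribed direction. For $l=i$, the symmetry of the heat kernel shows that the left-hand side equals
\begin{equation*}
\dot\tau_i^2\int_MJ_{\tau_i}(y,\xi(y))d\mu(y),
\end{equation*}
and (\ref{eqn:fisher}) applies. Let $i<l<r(i)$ and assume the claim for $l-1$. For $y\in M$ consider the vector field
\begin{equation*}
\xi_y(x)=p_{\tau_l}(x,y)^{1/2}K_{\tau_l}(x,y)^*\xi(y).
\end{equation*}
Then
\begin{equation*}
\begin{aligned}
\E_\theta\langle v^i_l,\xi(x_l)\rangle^2&=\int_M\E_\theta\langle v^i_{l-1},\xi_y(x_{l-1})\rangle^2d\mu(y)\\
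&\leq\Lambda\int_{M\times M}p_{\tau_l}(x,y)\abs{\xi(y)}^2d\mu(x)d\mu(y)=\Lambda\int_M\abs{\xi}^2d\mu.
\end{aligned}
\end{equation*}
The claim follows by induction.

Let $r=r(i)$ and put $\zeta_y(x)=p_{\tau_r}(x,y)^{-1/2}\nabla_xp_{\tau_r}(x,y)$. By (\ref{eqn:G}), and by (\ref{eqn:spread}) with $l=r-1$,
\begin{equation*}
\begin{aligned}
\E_\theta\abs{v^i_N}^2&\leq\E_\theta\abs{v^i_r}^2\leq2\tau_r\E_\theta J_{\tau_r}(x_{r-1},v^i_{r-1})\\
&=2\tau_r\int_M\E_\theta\langle v^i_{r-1},\zeta_y(x_{r-1})\rangle^2d\mu(y)\leq2\Lambda\tau_rI(\tau_r).
\end{aligned}
\end{equation*}
By (\ref{eqn:long}) and the monotonicity of $I$, we have $\tau_rI(\tau_r)\leq\frac12t_jI(t_j/4)$. In view of (\ref{eqn:rates}), we have shown that
\begin{equation*}
\E_\theta\abs{v^{2j-1}_N}^2+\E_\theta\abs{v^{2j}_N}^2\leq2\pi^2t_j^2I(t_j/4).
\end{equation*}
This implies (\ref{eqn:damped}).\qed
\end{proof}

We next turn the angles through a full period. The durations then vanish once each, and this allows us to pass from one sample of the chain to another.

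\begin{lemma}\label{lem:curves}
Let $\alpha\in\Theta$ be regular and put $\theta(s)=\alpha+\pi s(1,\dotsc,1)$. There exists a flow $Q_\alpha$ that is incompressible, realises $\eta_T$, depends measurably on $\alpha$, and satisfies
\begin{equation*}
\mathcal{A}(Q_\alpha)=\int_0^1\E_{\theta(s)}\abs{w_N}^2ds.
\end{equation*}
\end{lemma}
\begin{proof}
Note that $\theta(0)=\theta(1)=\alpha$. Each function $\tau_r(s)=\tau_r(\theta(s))$ vanishes at exactly one point $s_r$ of $[0,1]$, and $0<s_r<1$. We call $s$ regular if it is none of these points.

Let $(Y_0,\dotsc,Y_N)$ and $(Z_0,\dotsc,Z_N)$ both have law $\nu_\alpha$, with $Y_0=Z_0$, and let them be conditionally independent given $Y_0$. Let $\mathcal{F}_r$ be the $\sigma$-algebra generated by $Y_i,Z_i$ for $i\leq r$. Put $X_0(s)=Y_0$ for all $s$. For $r=1,\dotsc,N$ we shall define $X_r$ by the equation
\begin{equation}\label{eqn:ode}
\dot X_r(s)=w_r\big(\theta(s);X_0(s),\dotsc,X_r(s)\big),
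\end{equation}
solved on $[0,s_r)$ with $X_r(0)=Y_r$, and on $(s_r,1]$ with $X_r(1)=Z_r$. Write $v^i_r(s)$ for the value of $v^i_r$ along these curves. We prove by induction on $r$ the following assertions.
\begin{enumerate}[a)]
\item The curve $X_r$ is $\mathcal{F}_r$-measurable and almost surely extends to an absolutely continuous curve on $[0,1]$.
\item For regular $s$, the law of $X_r(s)$ given $\mathcal{F}_{r-1}$ is $P_{\tau_r(s)}\delta_{X_{r-1}(s)}$.
\item Almost surely $\abs{v^i_r(\cdot)}\in L^2(0,1)$ for all $i\leq r$.
\end{enumerate}

Assume that they hold for all indices from $1$ to $r-1$, and condition on $\mathcal{F}_{r-1}$. On a compact interval that avoids $s_r$ the duration $\tau_r$ is bounded away from zero. On such an interval the vector field
\begin{equation*}
b_s(y)=w_r\big(\theta(s);X_0(s),\dotsc,X_{r-1}(s),y\big)
\end{equation*}
is measurable in $s$, smooth in $y$ and tangent to $\partial M$. Its $C^2$ norm is at most a constant multiple of $1+\sum_{i<r}\abs{v^i_{r-1}(s)}$, which is integrable in $s$. Hence $b$ generates a flow of diffeomorphisms of $M$, and $X_r$ is well defined on $[0,1]\setminus\{s_r\}$.

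The densities $\rho_s=p_{\tau_r(s)}(X_{r-1}(s),\cdot)$ depend absolutely continuously on $s$ on the same intervals. As $\dot X_{r-1}=w_{r-1}$, the identity (\ref{eqn:cont}) says that
\begin{equation*}
\partial_s\rho_s+\dv(\rho_sb_s)=0\quad\text{for almost every }s.
\end{equation*}
Thus, on either side of $s_r$, the flow of $b$ carries the measures $\rho_s\mu$ onto one another. The conditional laws of $Y_r$ and $Z_r$ given $\mathcal{F}_{r-1}$ are $\rho_0\mu$ and $\rho_1\mu$ respectively. This proves b).

It follows that for regular $s$ the vector $(X_0(s),\dotsc,X_r(s))$ is distributed as $(x_0,\dotsc,x_r)$ under $\nu_{\theta(s)}$. By (\ref{eqn:undamped}) and (\ref{eqn:crude}),
\begin{equation*}
\E\int_0^1\abs{v^i_r(s)}^2ds\leq4\pi^2t_1C_M\int_0^1\big(1+\log_+(1/\tau_i(s))\big)ds<\infty.
\end{equation*}
This proves c). In particular $\abs{\dot X_r}$ is almost surely integrable, so $X_r$ has one-sided limits at $s_r$. For regular $s$ tending to $s_r$,
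\begin{equation*}
\E\,d\big(X_r(s),X_{r-1}(s)\big)^2=\sigma^2_{\tau_r(s)}\longrightarrow0.
\end{equation*}
Both limits are therefore almost surely equal to $X_{r-1}(s_r)$. This proves a) and completes the induction.

Let $Q_\alpha$ be the law of $X_N$. Every step of the construction is measurable in $\alpha$. The point $X_N(s)$ has law $\mu$ for regular $s$ and, by continuity, for all $s$. Given $Y_0$, the end-points $Y_N$ and $Z_N$ are independent with law $P_{T/2}\delta_{Y_0}$, so their joint law is $\eta_T$. The formula for the action follows from (\ref{eqn:ode}).\qed
\end{proof}

\begin{theorem}\label{thm:main}
Let $(M,d,\mu)$ be a compact, connected weighted Riemannian manifold with $\mu(M)=1$, with empty or convex boundary, and with $\Ric+\nabla^2V\geq0$. For every $T\in(0,\infty]$ there exists an incompressible flow $Q$ that realises $\eta_T$ and satisfies
\begin{equation*}
\mathcal{A}(Q)\leq900\int_{M\times M}d(x,y)^2d\eta_T(x,y).
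\end{equation*}
In particular, $\mu\otimes\mu$ is realised by an incompressible flow of action at most $900\sigma^2$.
\end{theorem}
\begin{proof}
Let first $T<\infty$. Denote by $d\theta$ the uniform probability measure on $\Theta$, and let $Q$ be the average of the flows $Q_\alpha$ with respect to it. Then $Q$ is incompressible and realises $\eta_T$. For each $s$ the vector $\theta(s)$ is uniformly distributed, so
\begin{equation*}
\mathcal{A}(Q)=\int_\Theta\E_\theta\Big\lvert\sum_{j=1}^kU_j\Big\rvert^2d\theta.
\end{equation*}

By (\ref{eqn:undamped}), (\ref{eqn:crude}) and the integrability of $\log\abs{\sin}$ and $\log\abs{\cos}$, for every $j$,
\begin{equation}\label{eqn:last}
\int_\Theta\E_\theta\abs{U_j}^2d\theta\leq C_Mt_j\big(1+\log_+(1/t_j)\big).
\end{equation}
Consider the reflection $\theta_j\mapsto-\theta_j$ of one angle. It preserves $d\theta$ and all the durations. Hence it preserves $\nu_\theta$, the indices $r(i)$, and the maps $K_{\tau_r}$ and $G_{\tau_r}$. It reverses the signs of $\dot\tau_{2j-1}$ and $\dot\tau_{2j}$ and fixes the remaining $\dot\tau_i$. Thus it changes $U_j$ into $-U_j$ and fixes $U_l$ for $l\neq j$. The mixed terms therefore vanish, and
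\begin{equation*}
\mathcal{A}(Q)=\sum_{j=1}^k\int_\Theta\E_\theta\abs{U_j}^2d\theta.
\end{equation*}

As $I$ is non-increasing,
\begin{equation*}
\int_{t_j/8}^{t_j/4}tI(t)dt\geq\frac3{128}t_j^2I(t_j/4).
\end{equation*}
The intervals $(t_j/8,t_j/4)$ are disjoint and lie in $(0,T)$. We use (\ref{eqn:damped}) and (\ref{eqn:budget}) for the scales $j<k$, and (\ref{eqn:last}) for the scale $k$. This gives
\begin{equation*}
\mathcal{A}(Q)\leq\frac{256\pi^2}3\sigma_T^2+C_Mt_k\big(1+\log_+(1/t_k)\big).
\end{equation*}
Now $256\pi^2/3<843$, $\sigma_T>0$, and $t_k\to0$ as $k\to\infty$. It suffices to take $k$ large.

As $T\to\infty$, we have $\eta_T\to\mu\otimes\mu$ and $\sigma_T\to\sigma$. The energy $\int_0^1\abs{\dot\gamma}^2ds$ is lower semi-continuous on $C([0,1],M)$ and has compact sublevel sets. By Prokhorov's theorem the flows just constructed have a weak limit point, which settles the case $T=\infty$.\qed
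\end{proof}

\begin{corollary}\label{cor:brenier}
Every probability measure $\eta$ on $M\times M$ with both marginals equal to $\mu$ is realised by an incompressible flow of action at most $3600\sigma^2$. For $\eta=\mu\otimes\mu$ the action cannot be less than $\sigma^2$.
\end{corollary}
\begin{proof}
Let $Q$ be the flow of Theorem \ref{thm:main} for $T=\infty$, and let $(Q_{x,y})$ be its disintegration with respect to the end-points. Let $(X,Y)$ have law $\eta$, and let $Z$ be an independent point with law $\mu$. Join $X$ to $Z$ by a curve with conditional law $Q_{X,Z}$, and $Z$ to $Y$ by a curve with conditional law $Q_{Z,Y}$. Each of the two curves has law $Q$. Their concatenation, run at double speed, is incompressible and has action $4\mathcal{A}(Q)$. The lower bound was noted after the definition of the action.\qed
\end{proof}

\begin{remark}\label{rem:logconcave}
The case $T=\infty$ of Theorem \ref{thm:main} holds for every log-concave probability measure $\mu$ on $\mathbb{R}^n$. Indeed, convolve $\mu$ with a Gaussian of small variance, restrict it to a large ball and normalise. The theorem applies to the resulting measures, which may be chosen to converge to $\mu$ together with their second moments. The corresponding flows have bounded actions and tight initial laws, so they have a weak limit point.
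\end{remark}

\section{Vector measures and the mass balance condition}\label{sec:vector}

For a Lipschitz map $u$ from $M$ to a metric space $(Y,d_Y)$ we write
\begin{equation*}
\abs{\nabla u}(x)=\limsup_{y\to x}\frac{d_Y(u(x),u(y))}{d(x,y)}.
\end{equation*}
If $u$ is a smooth map into a normed space, this is the operator norm of $Du(x)$. We denote by $\norm{\cdot}_p$ the norm of $L^p(\mu)$.

We shall need a theorem of E.~Milman \cite{Milman}; a proof by needle decomposition is given in \cite[Chapter 5]{Klartag}. It states that, under our curvature assumption, if $\norm{\varphi-\int\varphi d\mu}_1\leq R$ for all real $1$-Lipschitz functions $\varphi$, then the Cheeger constant of $M$ is at least $1/(CR)$. We may take $R=\sigma$. Thus every real Lipschitz function $\varphi$ with median $a$ satisfies $\norm{\varphi-a}_1\leq C\sigma\norm{\nabla\varphi}_1$. Applying this to $\abs{\varphi-a}^{p-1}(\varphi-a)$ and using H\"older's inequality, we get
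\begin{equation}\label{eqn:scalar}
\norm{\varphi-a}_p\leq Cp\,\sigma\norm{\nabla\varphi}_p\quad\text{for all }p\geq1.
\end{equation}

\begin{theorem}\label{thm:poincare}
Let $(M,d,\mu)$ be as in Theorem \ref{thm:main}, let $(Y,d_Y)$ be any metric space, and let $u\colon M\to Y$ be Lipschitz. Then for every $T\in(0,\infty]$
\begin{equation}\label{eqn:pseudo}
\int_{M\times M}d_Y(u(x),u(y))d\eta_T(x,y)\leq30\,\sigma_T\norm{\nabla u}_2.
\end{equation}
Moreover, for every $p\in[2,\infty)$,
\begin{equation}\label{eqn:poincare}
\Big(\int_{M\times M}d_Y(u(x),u(y))^pd\mu(x)d\mu(y)\Big)^{1/p}\leq Cp\,\sigma\norm{\nabla u}_p,
\end{equation}
where $C$ is a universal constant.
\end{theorem}
\begin{proof}
Along any absolutely continuous curve $\gamma$,
\begin{equation*}
d_Y\big(u(\gamma(0)),u(\gamma(1))\big)\leq\int_0^1\abs{\nabla u}(\gamma(s))\abs{\dot\gamma(s)}ds.
\end{equation*}
We integrate with respect to the flow $Q$ of Theorem \ref{thm:main}. By the Cauchy--Schwarz inequality and incompressibility, the integral of the right-hand side is at most $\norm{\nabla u}_2\mathcal{A}(Q)^{1/2}$. This is (\ref{eqn:pseudo}).

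Put $\varphi(x)=\int_Md_Y(u(x),u(y))d\mu(y)$. By the triangle inequality $\abs{\nabla\varphi}\leq\abs{\nabla u}$ and
\begin{equation*}
d_Y(u(x),u(y))\leq\varphi(x)+\varphi(y).
\end{equation*}
Let $a$ be a median of $\varphi$. Markov's inequality and (\ref{eqn:pseudo}) with $T=\infty$ give
\begin{equation*}
a\leq2\int_M\varphi d\mu\leq60\,\sigma\norm{\nabla u}_p.
\end{equation*}
The left-hand side of (\ref{eqn:poincare}) is at most $2a+2\norm{\varphi-a}_p$, and (\ref{eqn:scalar}) concludes the proof.\qed
\end{proof}

\begin{remark}
For $p=2$ and $u$ the identity map of $M$, the left-hand side of (\ref{eqn:poincare}) equals $\sigma$, and $\abs{\nabla u}=1$. So on every $M$ the best constant valid for all targets lies between $\sigma$ and $2C\sigma$. Applying (\ref{eqn:pseudo}) to the identity map into a conformal metric $\rho^2g$, with $\rho$ smooth and positive, we see also that the mean distance in that metric is at most $30\,\sigma\norm{\rho}_2$.
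\end{remark}

Optimal transport of vector measures has a divergence formulation \cite{Ciosmak2}. In it one looks for a matrix-valued flux with prescribed divergence, and the cost is the integral of its nuclear norm, the norm dual to the operator norm. The next corollary provides a flux whose density is controlled independently of the dimension, of the number of components, and of the norm placed on them.

\begin{corollary}\label{cor:flux}
Let $E$ be a finite-dimensional normed space and let $q\in(1,2]$. Suppose that $f\in L^q(\mu;E^*)$ and $\int_Mfd\mu=0$. Then there is a measurable section $\Xi$ of $TM\otimes E^*$ such that
\begin{equation*}
\int_M\langle u,f\rangle d\mu=\int_M\langle Du,\Xi\rangle d\mu\quad\text{for all smooth }u\colon M\to E,
\end{equation*}
and whose nuclear norm $\abs{\Xi}_*$ satisfies
\begin{equation*}
\big\lVert\abs{\Xi}_*\big\rVert_q\leq\frac{C\sigma}{q-1}\norm{f}_q.
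\end{equation*}
\end{corollary}
\begin{proof}
Let $p=q/(q-1)$, so that $2\leq p\leq2/(q-1)$. By H\"older's and Jensen's inequalities and (\ref{eqn:poincare}),
\begin{equation*}
\Big\lvert\int_M\langle u,f\rangle d\mu\Big\rvert\leq\Big\lVert u-\int_Mud\mu\Big\rVert_p\norm{f}_q\leq Cp\,\sigma\norm{\nabla u}_p\norm{f}_q.
\end{equation*}
Thus $Du\mapsto\int_M\langle u,f\rangle d\mu$ is a bounded functional on a subspace of the space of $L^p$ sections of $\mathrm{Hom}(TM,E)$, taken with the operator norm. We extend it by the Hahn--Banach theorem and represent the extension by an $L^q$ section of the dual bundle.\qed
\end{proof}

We now come back to the mass balance condition. For a curve $\gamma\colon[0,1]\to M$ let $\mu_\gamma$ be the image of the Lebesgue measure under $\gamma$, and let $\ell(\gamma)$ be the length of $\gamma$. The decomposition below is chosen before the constraints are.

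\begin{corollary}\label{cor:balance}
For every integer $l\geq1$ there is a probability measure $Q_l$ on curves such that
\begin{equation*}
\mu=\int\mu_\gamma\,dQ_l(\gamma),\qquad\Big(\int\ell(\gamma)^2dQ_l(\gamma)\Big)^{1/2}\leq30\,l\sigma,
\end{equation*}
and such that for every separable Hilbert space $\mathcal{H}$ and every $f\in L^2(\mu;\mathcal{H})$ with $\int_Mfd\mu=0$,
\begin{equation*}
\int\Big\lVert\int_Mfd\mu_\gamma\Big\rVert^2dQ_l(\gamma)\leq\frac2l\int_M\norm{f}^2d\mu.
\end{equation*}
\end{corollary}
\begin{proof}
Let $Q$ and $(Q_{x,y})$ be as in the proof of Corollary \ref{cor:brenier}. Take independent points $X_0,\dotsc,X_l$ with law $\mu$. Given these, take independent curves $\gamma_i$ with laws $Q_{X_{i-1},X_i}$, for $i=1,\dotsc,l$. Let $Q_l$ be the law of their concatenation $\gamma$, in which each piece takes time $1/l$. Every $\gamma_i$ has law $Q$, and this gives the first two assertions.

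The random vectors $F_i=\int_Mfd\mu_{\gamma_i}$ have mean zero, and $\E\norm{F_i}^2\leq\norm{f}_2^2$. Those with odd indices are independent, and so are those with even indices. Hence
\begin{equation*}
\E\Big\lVert\sum_{i=1}^lF_i\Big\rVert^2\leq2\sum_{i=1}^l\E\norm{F_i}^2\leq2l\norm{f}_2^2.
\end{equation*}
It remains to note that $\int_Mfd\mu_\gamma=\frac1l\sum_{i=1}^lF_i$.\qed
\end{proof}

Finally, we show that the exact decomposition known in Euclidean space has no counterpart outside constant curvature. The proof is a reduction to Cartan's axiom of planes, and it does not use the curvature assumption. Much more is known about the scarcity of convex sets in generic manifolds; see Lytchak and Petrunin \cite{LP}.

By an \emph{$m$-leaf} we mean a subset of an embedded totally geodesic submanifold of dimension at most $m$, any two points of which are joined within the subset by a minimising geodesic of $M$.

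\begin{proposition}\label{pro:rigid}
Let $2\leq m\leq n-1$. Suppose that for every bounded Borel $f\colon M\to\mathbb{R}^m$ with $\int_Mfd\mu=0$, the measure $\mu$ is a mixture of probability measures $\mu_\beta$, each concentrated on an $m$-leaf and satisfying $\int_Mfd\mu_\beta=0$. Then $M$ has constant sectional curvature.
\end{proposition}
\begin{proof}
Let $x$ be an interior point and let $e_1,e_2,z\in T_xM$ be orthonormal. Since $m\leq n-1$, we may complete $e_1,e_2$ to an orthonormal system $e_1,\dotsc,e_m$ orthogonal to $z$. Fix a small $r>0$. Let $B_0$ be the ball of radius $\epsilon$ centred at $x$, and let $B_i$ be the ball of radius $\epsilon$ centred at $\exp_x(re_i)$. Apply the assumption to the map with components
\begin{equation*}
f_i=\frac{\mathbf{1}_{B_i}}{\mu(B_i)}-\frac{\mathbf{1}_{B_0}}{\mu(B_0)},\qquad i=1,\dotsc,m.
\end{equation*}
Some $\mu_\beta$ charges $B_0$, and by mass balance it charges every $B_i$. Its leaf thus contains points $y_i\in B_i$, $i=0,\dotsc,m$.

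For small $r$ and $\epsilon$ the minimising geodesic from $y_0$ to $y_i$ is unique. The vectors $\exp_{y_0}^{-1}(y_i)$ are therefore tangent to a totally geodesic submanifold of dimension at most $m$. They converge to $re_i$ as $\epsilon\to0$, so for small $\epsilon$ they span its tangent space at $y_0$. That space is invariant under the curvature tensor $\mathrm{R}$ of $M$. In the limit we obtain
\begin{equation*}
\langle\mathrm{R}(e_1,e_2)e_2,z\rangle=0.
\end{equation*}
As the orthonormal triple was arbitrary, for each unit vector $e$ the operator $\mathrm{R}(\cdot,e)e$ is scalar on $e^\perp$. Hence the sectional curvature at $x$ does not depend on the plane. Since $n\geq3$, Schur's lemma shows that it is constant.\qed
\end{proof}

\end{document}
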